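\documentclass[12pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Rational curves on Calabi--Yau manifolds]
{Rational curves on Calabi--Yau manifolds of large Picard number}
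\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a simply connected projective manifold with trivial canonical bundle contains a rational curve if its Picard number exceeds its dimension.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

\footnotetext[1]{2020 Mathematics Subject Classification. Primary: 14J32. Secondary: 14C20, 14E30.}

This paper proves the following existence theorem for rational curves (varieties are defined over $\C$, and $\rho$ denotes the Picard number):

\begin{thm}\label{main}
Let $X$ be a simply connected projective manifold with trivial canonical bundle. If $\rho(X)>\dim X$, then $X$ contains a rational curve.
\end{thm}

Without simple connectedness the same holds for $\rho(X)>(\dim X)^2$, and that bound is sharp (Corollary~\ref{c1}).

Rational curves are conjectured to exist on every simply connected Calabi--Yau manifold. For threefolds, this was proved for large Picard number by Wilson~\cite{Wi}, and for $\rho>13$ by Heath-Brown and Wilson~\cite{HW}. Other results on threefolds start from a non-ample divisor which is effective or nef (Peternell~\cite{Pe}, Oguiso~\cite{Og}, Diverio--Ferretti~\cite{DF}). In higher dimension, rational curves were found on Calabi--Yau manifolds with an elliptic fibration, or with an abelian fibration over a curve (Diverio--Fontanari--Martinelli~\cite{DFM}, see also Anella~\cite{An}). We know of no earlier criterion in terms of the Picard number alone in dimension four or more.

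The conjecture remains open for small Picard number. Note that a bound in Theorem~\ref{main} of order $o(\dim X)$ would imply all of it, as one sees from the powers $X^k$. Our proof reduces the conjecture to Picard number one and to one further class of even dimensional manifolds (Corollary~\ref{red}).

The proof is by induction along fibrations. The main obstacle is that the boundary of the nef cone might have no rational points, so that there is no fibration to start with. The next result confines this to a very special situation. A {\em strict Calabi--Yau manifold} is a simply connected projective manifold of dimension $n\ge 3$, with trivial canonical bundle and no non-zero holomorphic $p$-forms for $0<p<n$.

\begin{thm}\label{rat}
Let $X$ be a strict Calabi--Yau manifold of dimension $n$, with $\rho(X)\ge 2$. Assume that every non-trivial nef line bundle on $X$ is ample. Then:
\begin{itemize}
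\item[(1)] $n$ is even, and the form $D\mapsto D^n$ is proportional to $q^{n/2}$, for an anisotropic quadratic form $q$ on $N^1(X)_\Q$.
\item[(2)] $\rho(X)\le 4$, and $\Aut(X)$ is infinite.
\end{itemize}
\end{thm}

We deduce this from an estimate for the second Chern class. For an ample $\R$-divisor $D$, set
$$
\gamma(D)=\frac{c_2(X)\cdot D^{n-2}}{(D^n)^{(n-2)/n}},\qquad
\lambda(D)=\inf_M\frac{M\cdot D^{n-1}}{(D^n)^{(n-1)/n}},
$$
where $M$ runs over the non-trivial pseudoeffective line bundles. Both functions are continuous and invariant under scaling.

\begin{thm}\label{chern}
For every $n\ge 3$ there is a constant $C>1$ with the following property. If $D$ is an ample $\R$-divisor on a strict Calabi--Yau manifold of dimension $n$, and $\lambda(D)>C$, then $C^{-1}\le \gamma(D)\le C$.
\end{thm}

For other Chern class bounds on polarized threefolds, see Kanazawa~\cite{Kan}. The lower bound in Theorem~\ref{chern} adapts an idea from OpenAI's proof of nonvanishing~\cite{O1}, in the Wronskian form explained by Cao and P\u aun (\cite{CaP}, Section 7). There one considers a $\bP^1$-bundle over $X\times X$, and compares jets at a general point with jets along the diagonal. We make the comparison on the projectivized tangent bundle of $X\times X$, and use holonomy to control the jets at a general point. The induction in Theorem~\ref{main} relies on the semiampleness theorem of the recent preprint~\cite{O2}, recalled as Theorem~\ref{sa}. Theorems~\ref{rat} and~\ref{chern} do not depend on it.

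Section 1 contains the facts we need on tensor bundles and successive minima. In Section 2 we attach a distribution to a divisor whose width is large compared with its volume. Theorems~\ref{chern} and~\ref{rat} are proved in Section 3, and Theorem~\ref{main} in Section 4.

\section{Preliminary}

We write $\bP(E)$ for the bundle of lines in a vector bundle $E$, and $\xi$ for the class of $\cO(1)$. Pullbacks of divisors are often omitted from the notation. In a multiple $mL$ of a $\Q$-divisor, $m$ is a sufficiently divisible positive integer. A {\em contraction} is a surjective morphism with connected fibres onto a normal projective variety.

\subsection{Manifolds with trivial canonical bundle}

A projective manifold with $K\equiv 0$ has a finite \'etale Galois cover $A\times W$, where $A$ is an abelian variety and $W$ is a product of strict Calabi--Yau and hyperk\"ahler manifolds. The Galois group acts diagonally on $A\times W$ (Beauville~\cite{Be}). We call strict Calabi--Yau and hyperk\"ahler manifolds, including K3 surfaces, {\em irreducible}.

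Let $X$ be irreducible. Then numerical and linear equivalence coincide, $H^0(X,T_X)=0$, and $T_X$ is stable for every polarization. We have $c_2(X)\cdot D^{n-2}>0$ for $D$ ample, and $c_2(X)$ is non-negative on products of nef classes~\cite{Mi}. If $X$ is a strict Calabi--Yau manifold, its Ricci-flat K\"ahler metrics have holonomy $SU(n)$. We need the following special cases of two recent theorems.

\begin{thm}[\cite{O2}]\label{sa}
On a projective manifold with trivial canonical bundle, every nef line bundle is numerically equivalent to a semiample $\Q$-divisor.
\end{thm}

\begin{thm}[Serebrennikov~\cite{Se}]\label{fin}
On a projective manifold $X$ with trivial canonical bundle, the ample integral classes of a given volume form finitely many $\Aut(X)$-orbits.
\end{thm}

\subsection{Tensor bundles}

Let $X$ be a strict Calabi--Yau manifold. A {\em tensor bundle} is a bundle associated with $T_X$ by a representation of $GL_n$. Its holomorphic sections are parallel for a Ricci-flat K\"ahler metric, by Bochner's principle. The symmetric power $S^j\Omega_X$ has rank $r_j=\binom{j+n-1}{n-1}$.

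\begin{lem}\label{ten}
Let $\cV$ be a tensor bundle and $D$ an ample $\Q$-divisor.
\begin{itemize}
\item[(1)] If $M$ is a line bundle and $H^0(\cV\otimes M)\ne 0$, then $M$ is pseudoeffective.
\item[(2)] For every subsheaf $\cG\subseteq \cV$,
$$
h^0(\cG(mD))\le \rank(\cG)\Big(\frac{D^n}{n!}m^n+O(m^{n-1})\Big),
$$
where the error term depends only on $X$ and $D$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Since $T_X\simeq\Omega_X^{n-1}$, we may assume $\cV=\Omega_X^{\otimes k}$. Torsion free quotients of $\Omega_X^{\otimes k}$ have pseudoeffective determinant, because $K_X$ is pseudoeffective (Campana--P\u aun~\cite{CP}). Apply this to the quotient by the saturation of $M^{-1}$.

(2) By the Mehta--Ramanathan theorem, there is a very ample $H=aD$ such that $\Omega_X$, and hence every tensor bundle, is semistable on a general complete intersection curve of $|H|$. Let $X=X_n\supset\cdots\supset X_1$ be a flag cut out by members of $|H|$ which are general with respect to $\cG$. Then $h^0(X_1,\cG(kH))$ is zero for $k<0$, and at most $\rank(\cG)(kH^n+1)$ for $k\ge 0$. We conclude from
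$$
h^0(X_i,\cG(kH))\le \sum_{k'\le k}h^0(X_{i-1},\cG(k'H)).
$$
\end{proof}

\subsection{Successive minima}

Let $L$ be a big $\Q$-divisor on a projective manifold $V$ of dimension $d$, and let $z\in V$ be very general. For $t\ge 0$, let $\Bs_t(z)$ be the common zero locus of the sections $s\in H^0(mL)$ with $\ord_z s>tm$, for all $m$. The numbers
$$
e_j=\min\{t\ge 0;\ \dim_z\Bs_t(z)\ge j\}\qquad (1\le j\le d)
$$
are the successive minima of Ambro and Ito~\cite{AI}, listed here in increasing order. They are positive and independent of $z$. The last one is the {\em width} $w(L)$, the supremum of $\ord_z(s)/m$ over non-zero sections $s\in H^0(mL)$. By~\cite{AI},
\begin{equation}\label{mink}
e_1\cdots e_d\le \vol(L)\le d!\,e_1\cdots e_d,\qquad \vol(L)\le w(L)^d.
\end{equation}

For fixed $m$, let $\cK_l$ be the kernel of the jet map $H^0(mL)\otimes\cO_V\to J^{l-1}(mL)$, and set
$$
\gr_l=\cK_l/\cK_{l+1}\subseteq S^l\Omega_V(mL).
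$$
The fibre of $\gr_l$ at $z$ consists of the initial forms of the sections of order $l$ at $z$. We have $\sum_l\rank(\gr_l)=h^0(mL)$ and $\sum_l c_1(\gr_l)=0$.

The next lemma is the differentiation argument of Ein, K\"uchle and Lazarsfeld~\cite{EKL}, as used by Nakamaye~\cite{Na}.

\begin{lem}\label{diff}
Let $F\subseteq \Bs_t(z)$ be a subvariety through $z$. Then $\mult_F s\ge \ord_z s-tm$ for every $s\in H^0(mL)$.
\end{lem}

\begin{proof}
Set $k=\lfloor tm\rfloor+1$ and $p=\ord_z s$. We may assume $p\ge k$. For $y$ in a dense open subset $V^0$, the base loci of the fibres $\cK_k(y)$ form a closed subset of $V^0\times V$. Let $\Gamma$ be a component containing $\{z\}\times F$. Since $z$ is general, $\Gamma$ contains the diagonal, so it dominates the second factor.

Extend $s$ to a local section $s(y,u)$ of $\cK_p$. Its derivatives in $y$ of order at most $p-k$ are sections of $\cK_k$, so they vanish on $\Gamma$. The $y$-directions span the normal space of $\Gamma$ at a general point. Therefore $s(y,u)$ has multiplicity at least $p-k+1$ along $\Gamma$. Now restrict to $y=z$.
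\end{proof}

\begin{lem}\label{jets}
Assume $w(L)^d\le C\vol(L)$. Then there is $c>0$, depending only on $d$ and $C$, such that $H^0(mL)$ generates jets of order $\lfloor c\,w(L)m\rfloor$ at $z$ for $m\gg 0$.
\end{lem}

\begin{proof}
If $s(y,u)$ is a local section of $\cK_p$ with initial form $g$ at $y=z$, then the term of degree $p-1$ of $\partial s/\partial y_j$ is $-\partial_jg$. Thus the span of the initial forms is stable under differentiation. The set of their lexicographic leading monomials is therefore closed under taking divisors. It has $h^0(mL)$ elements, with exponents in $[0,w(L)m]^d$. For $c<(C\,d\cdot d!)^{-1}$ and $m\gg 0$, one of them has all exponents at least $c\,w(L)m$. Hence the set contains every monomial of degree at most $c\,w(L)m$.
\end{proof}

\section{Divisors of large width}

A curve class is {\em movable} if it is non-negative on effective divisors~\cite{BDPP}. For slopes with respect to a movable class, Harder--Narasimhan filtrations exist, and the maximal slope $\mu_{\max}$ is additive under reflexive tensor products~\cite{GKP}.

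That a gap between the successive minima leads to a foliation goes back to Nakamaye~\cite{Na} and Hwang--Keum~\cite{HK}; compare also Fulger--Lozovanu~\cite{FL}. We need a bound for the degree of this foliation. It is in the spirit of the instability estimate of Ramanan--Ramanathan~\cite{RR}.

\begin{prop}\label{gap}
For every $d$ there is a constant $C_d$ with the following property. Let $V$ be a projective manifold of dimension $d$, and let $\alpha$ be a movable class with $\mu_{\max}(\Omega_V)\le 0$. Let $L$ be a big $\Q$-divisor of width $w$, such that $w^d>C_d\vol(L)$. Then there is a saturated subsheaf $0\ne\cU\subsetneq T_V$ satisfying:
\begin{itemize}
\item[(1)] Its annihilator $\cU^\perp\subset\Omega_V$ has $-c_1(\cU^\perp)\cdot\alpha\le C_d(L\cdot\alpha)/w$.
\item[(2)] A very general point of $V$ lies on a subvariety $F$ such that $T_yF=\cU_y$ for general $y\in F$, and such that $\mult_F s\ge wm/2$ for some $m$ and some non-zero $s\in H^0(mL)$.
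\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1}. Set $\theta_d=1$ and $\theta_j=\theta_{j+1}^d/(8d\cdot d!)$. If $C_d\ge \prod_j\theta_j^{-1}$, then (\ref{mink}) gives $e_i<\theta_iw$ for some $i<d$. Take the largest such $i$, and set $e=e_i$ and $\theta=\theta_{i+1}^d/d!$. Then
$$
e_{i+1}\ge\theta_{i+1}w,\qquad e<\frac{\theta w}{8d},\qquad 2\,d!\,e<e_{i+1}.
$$

Let $z$ be very general. For $v\in T_zV$ and a form $g$, let $\deg_vg$ be the largest $k$ with $\partial_v^kg\ne 0$. Let $N(v)$ be the supremum of $\deg_v(g)/m$ over the initial forms $g$ of sections of $mL$, for all $m$. Counting monomials, we obtain
\begin{equation}\label{box}
\vol(L)\le d!\,N(v_1)\cdots N(v_d)\quad\mbox{for every basis }v_1,\ldots,v_d.
\end{equation}
Let $v$ lie in the tangent cone of $\Bs_t(z)$ at $z$. By Lemma~\ref{diff}, an initial form of degree $p$ has multiplicity at least $p-tm$ at $v$. This means that $N(v)\le t$. Hence we may choose a basis with $N(v_j)\le e_j$ for every $j$.

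Let $U_z$ be the span of $v_1,\ldots,v_i$. A vector $v\notin U_z$ can replace some $v_j$ with $j>i$ in this basis. By (\ref{mink}) and (\ref{box}), it satisfies $N(v)\ge e_{i+1}/d!>e$. Thus $\{N\le e\}\subseteq U_z$. The set $\{N\le e\}$ contains the tangent cone of $\Bs_e(z)$, which has dimension $i$. So these three sets coincide.

For each $m$, the conditions $\deg_vg\le em$ define a closed subset of the tangent bundle over a dense open subset of $V$. Over the generic point, finitely many $m$ suffice to cut out the intersection of these subsets. Therefore the spaces $U_z$ are the very general fibres of a saturated subsheaf $\cU\subset T_V$ of rank $i$.

{\em Step 2}. Let $F$ be an $i$-dimensional component of $\Bs_e(z)$ through $z$. Since $2e<e_{i+1}$, it is also a component of $\Bs_{2e}(z)$. A very general $y\in F$ is very general in $V$, and Lemma~\ref{diff} gives $\Bs_e(y)\subseteq\Bs_{2e}(z)$. Hence $\Bs_e(y)=F$ near $y$, and $U_y=T_yF$. A section with $\ord_zs\ge 3wm/4$ has $\mult_Fs\ge wm/2$, again by Lemma~\ref{diff}. This proves (2).

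{\em Step 3}. Set $\cN=\cU^\perp$ and $\delta=-c_1(\cN)\cdot\alpha\ge 0$. Then $\mu_{\max}(\Omega_V/\cN)\le\delta$. Choose linear coordinates $x_1,\ldots,x_d$ on $T_zV$ such that $\partial/\partial x_j=v_j$ for $j\le i$, and such that the basis $x_{i+1},\ldots,x_d$ of $\cN_z$ is adapted to the Harder--Narasimhan filtration of $\cN$. For $j>i$, let $\mu_j$ be the slope of the factor to which $x_j$ belongs. Thus $\mu_j\le 0$ and $\sum_{j>i}\mu_j=-\delta$. For $j\le i$, set $\mu_j=\delta$.

This filtration of $\Omega_V$ induces a filtration of $S^l\Omega_V$, whose terms are spanned at $z$ by monomials. In codimension one, its graded pieces are tensor products of symmetric powers of $\Omega_V/\cN$ and of the factors of $\cN$. The piece containing $x^a$ has maximal slope at most $\sum_ja_j\mu_j$. Order the monomials compatibly with the filtration, and let $\Sigma$ be the set of leading exponents of the initial forms of $H^0(mL)$. The rank of each induced graded piece of $\gr_l$ is the number of elements of $\Sigma$ which belong to it. Therefore
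$$
0=\sum_lc_1(\gr_l)\cdot\alpha\le\sum_{a\in\Sigma}\Big(mL\cdot\alpha+\sum_ja_j\mu_j\Big).
$$
The set $\Sigma$ lies in the box given by $a_j\le e_jm$ for $j\le i$ and $a_j\le wm$ for $j>i$. By (\ref{mink}), its density in this box is at least $\theta-o(1)$. So for $j>i$ the average of $a_j$ over $\Sigma$ is at least $(\theta/2-o(1))wm$. Letting $m\to\infty$, we obtain
$$
0\le L\cdot\alpha+de\delta-\theta w\delta/2\le L\cdot\alpha-\theta w\delta/4,
$$
which proves (1).
\end{proof}

Let now $X$ be a strict Calabi--Yau manifold and $D$ an ample $\Q$-divisor. Write $\deg M=M\cdot D^{n-1}$, and consider
$$
Y=\bP(T_X),\qquad Z=\bP(T_{X\times X}).
$$
Define curve classes $\alpha$ by $(j\xi+M)\cdot\alpha=\deg M$ on $Y$, and by $(j\xi+M_1\boxtimes M_2)\cdot\alpha=\deg M_1+\deg M_2$ on $Z$. They are movable, by Lemma~\ref{ten}(1) and the K\"unneth formula. The group $\C^*$ acts on $Z$ by $t\cdot[v_1,v_2]=[tv_1,v_2]$.

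\begin{lem}\label{hol}
Let $V$ be $Y$ or $Z$. Then $\mu_{\max}(\Omega_V)\le 0$. Let moreover $0\ne\cU\subsetneq T_V$ be a saturated subsheaf such that $-c_1(\cU^\perp)\cdot\alpha<\deg M$ for every non-trivial pseudoeffective line bundle $M$ on $X$. Then:
\begin{itemize}
\item[(1)] If $V=Y$, the fibres of $Y\to X$ are tangent to $\cU$.
\item[(2)] If $V=Z$, the $\C^*$-orbits are tangent to $\cU$.
\end{itemize}
\end{lem}

\begin{proof}
{\em Step 1}. Write $V=\bP(T_B)$, with $B=X$ or $X\times X$. Let $\cN\subseteq\Omega_V$ have rank $p$ and determinant $-j\xi-M$. It defines a non-zero $M$-valued holomorphic $p$-form $\sigma$ on the total space of $T_B$, homogeneous of degree $j$ in the fibre coordinates $v$. Let $b$ be the largest number of factors $dv$ which occurs in $\sigma$. The corresponding component is a non-zero section
$$
\sigma_b\in H^0(B,\Omega_B^{p-b}\otimes\Omega_B^b\otimes S^{j-b}\Omega_B\otimes M).
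$$
By Lemma~\ref{ten}(1), $M$, or each of its two factors, is pseudoeffective. Hence $c_1(\cN)\cdot\alpha\le 0$.

Now let $\cN=\cU^\perp$. By assumption $M$ is trivial. Fix a Ricci-flat K\"ahler metric on $X$, and give $X\times X$ the product metric. Then $\sigma_b$ is parallel.

{\em Step 2}. At a general point $(x,v)$ of $T_B$, let $U$ be the inverse image of $\cU$. Let $U'\subseteq T_xB$ be its vertical part, which contains $v$, and let $U''\subseteq T_xB$ be its projection to the base. At this point,
$$
\sigma_b=(\varphi_1\wedge\cdots\wedge\varphi_{p-b})\otimes(\psi_1\wedge\cdots\wedge\psi_b),
$$
where the $\varphi_k$ and the $\psi_k$ are bases of the annihilators of $U''$ and $U'$, respectively. The tensor $\sigma_b$ is invariant under the complexified holonomy group, which is $SL_n$ or $SL_n\times SL_n$. So $U'$ and $U''$ are invariant under the stabilizer of $v$ in this group.

Let $\Theta$ be the curvature of $T_B$. We claim that
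\begin{equation}\label{curv}
\Theta(u,\bar u')v\in U'\quad\mbox{for all }u\in U'',\ u'\in T_xB.
\end{equation}
We may assume $b>0$. Expand $\sigma=\sum_{k\le b}\sigma_k$ in the coframe formed by the differentials of the base coordinates and the connection forms $\eta=dv+\Gamma v$, with $k$ counting the factors $\eta$. Since $\bar\partial\eta=\Theta v$, the equation $\bar\partial\sigma=0$ gives
$$
\bar\partial\sigma_{b-1}+\Theta\cdot\sigma_b=0,
$$
where $\Theta$ acts as the derivation which replaces $\eta$ by $\Theta v$. Regard $\Theta$ as a $(0,1)$-form with values in $\Omega_B\otimes\operatorname{End}T_B$. It is $\bar\partial^*$-closed, by the Bianchi identity and Ricci-flatness. Its image $\Theta\cdot\sigma_b$ under a parallel bundle map is $\bar\partial^*$-closed too. Being $\bar\partial$-exact, this image vanishes. This says that each form $\psi_k(\Theta(\cdot,\bar u')v)$ lies in the span of the $\varphi$'s, which is (\ref{curv}).

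{\em Step 3}. On $X$, we cannot have $\Theta(v,\bar u')v\in\C v$ for all $u'$ and all general $(x,v)$. Indeed, for fixed $u'$ there would be a linear form $\ell$ with $2\Theta(v,\bar u')u=\ell(v)u+\ell(u)v$. Taking the trace in $u$ gives $\ell=0$, so the metric would be flat.

Let $V=Y$. The non-zero subspaces invariant under the stabilizer of $v$ are $\C v$ and $T_xX$. If $U'=\C v$, then $U''\ne 0$ because $\cU\ne 0$. Hence $v\in U''$, and (\ref{curv}) contradicts the previous paragraph. So $U'=T_xX$, which is (1).

Let $V=Z$ and $v=(v_1,v_2)$. Applying a transvection, we see that an invariant subspace which contains a vector $(u_1,u_2)$ with $u_1\notin\C v_1$ contains $(v_1,0)$. The same holds with the factors exchanged. Assume $(v_1,0)\notin U'$. Then $(0,v_2)\notin U'$, so $U'=\C v$ and $U''\ne 0$. After exchanging the factors if necessary, $U''$ contains a vector $(v_1,u_2)$. By (\ref{curv}), $(\Theta(v_1,\bar u')v_1,0)$ lies in $\C v$ for every $u'$, so it is zero. This is again a contradiction, and (2) follows.
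\end{proof}

\section{The second Chern class}

\begin{proof}[Proof of Theorem~\ref{chern}]
We may assume that $D$ is a $\Q$-divisor with $1\le D^n\le 2$. Then every non-trivial pseudoeffective line bundle has degree at least $\lambda=\lambda(D)$. The letters $c,C$ denote positive constants depending only on $n$, which may change from line to line. We assume that $\lambda$ is large in terms of $n$.

{\em Step 1}. We have $w(D)\le C$. Otherwise, Proposition~\ref{gap} with $\alpha=D^{n-1}$ gives a proper non-zero subsheaf $\cU^\perp\subset\Omega_X$ such that $M=-c_1(\cU^\perp)$ has degree at most $C$. But $M$ is pseudoeffective by Lemma~\ref{ten}(1), and non-trivial by stability. This is impossible for large $\lambda$.

By Lemma~\ref{jets}, there is $\epsilon=\epsilon(n)>0$ such that the sheaves $\gr_l$ of $H^0(mD)$ have full rank $r_l$ for $l\le\epsilon m$ and $m\gg 0$.

{\em Step 2}. Set $\tau=1/(4n)$ and $\eta=(\tau/2)^{n-1}/4$. For a positive integer $b$, let $\cG_l\subseteq\gr_l(bmD)$ be the subsheaf generated by global sections. The filtration $\cK_l$ gives
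$$
h^0(mD)\,h^0(bmD)\le\sum_lh^0(\cG_l).
$$
Since $\cG_l\subseteq S^l\Omega_X((b+1)mD)$, Lemma~\ref{ten}(2) yields
$$
\sum_l(\rank\gr_l-\rank\cG_l)\le\Big(1-\frac{b^n}{(b+1)^n}+o(1)\Big)h^0(mD)\le \frac{Cm^n}{b}.
$$
The sum of the $r_l$ over $\epsilon m/2\le l\le\epsilon m$ is at least $cm^n$. So for a suitable $b=b(n)$ and $m\gg 0$, some $l$ in this range satisfies $r:=\rank\cG_l\ge(1-\eta)r_l$. Fix such $m$ and $l$, and set $\kappa=(b+1)m/l\le C$.

{\em Step 3}. Let $\pi\colon Y\to X$ be the projection. Let $\Sigma\subseteq Y$ be the closed set of points at which every section of $l(\xi+\kappa D)$ has order greater than $\tau l$. We claim that $\pi(\Sigma)$ has codimension at least two.

Choose $r$ generically independent sections of $S^l\Omega_X(l\kappa D)$, and let $\omega\ne 0$ be their wedge product. Let $(x,[v])\in\Sigma$. In a local trivialization of $T_X$, use the fibrewise Taylor coefficients at $[v]$ as coordinates on $S^l\Omega_X$. Since $l$ is large, at least $2\eta r_l$ of these coefficients have order at most $\tau l/2$. On our sections, they vanish at $x$ to order at least $\tau l/2$. Every $r\times r$ minor involves at least $\eta r_l$ of them, so
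$$
\ord_x\omega\ge\eta\tau r_ll/2.
$$
In particular $\pi(\Sigma)\ne X$. If $\pi(\Sigma)$ contains a prime divisor $G$, then $rl\kappa D-(\eta\tau r_ll/2)G$ is pseudoeffective by Lemma~\ref{ten}(1). Hence $\deg G\le C$, which is impossible for large $\lambda$.

{\em Step 4}. Let $f\colon\Gamma\to X$ be a non-constant map from a smooth projective curve, with image not contained in $\pi(\Sigma)$. We claim that
$$
\mu:=\mu_{\max}(f^*T_X)\le 4\kappa\deg f^*D.
$$
The argument is an algebraic counterpart of Demailly's regularization estimate~\cite{De}. Assume $\mu>0$. After passing to a finite cover of $\Gamma$, there is a line subbundle of $f^*T_X$ of degree between $\mu/2$ and $\mu$. It defines a lift $g\colon\Gamma\to Y$ with $-\mu\le\deg g^*\xi\le-\mu/2$. We have $\mu_{\max}(f^*\Omega_X)\le(n-1)\mu$ and $\Omega_{Y/X}\subset\pi^*\Omega_X(-\xi)$. Hence $\mu_{\max}(g^*\Omega_Y)\le n\mu$.

Some section of $l(\xi+\kappa D)$ has multiplicity $p\le\tau l$ along $g(\Gamma)$. Its $p$-jet is a non-zero section of $g^*(S^p\Omega_Y(l\xi+l\kappa D))$. Therefore
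$$
0\le\tau ln\mu-l\mu/2+l\kappa\deg f^*D,
$$
and the claim follows.

Take $H=aD$ and a general flag $X_n\supset\cdots\supset X_1$ as in the proof of Lemma~\ref{ten}. The surface $S=X_2$ meets $\pi(\Sigma)$ in a finite set. So for $E=T_X$ and for $E=\Omega_X$, the class $\xi+\kappa'D$ is nef on $\bP(E|_S)$, where $\kappa'=4n\kappa$. Its top self-intersection is non-negative, that is
$$
c_2(X)\cdot D^{n-2}\le\binom{n+1}{2}\kappa'^2D^n.
$$
This is the upper bound for $\gamma=\gamma(D)$.

{\em Step 5}. Fix a positive integer $R$. The constants $c,C$ will not depend on it. Let $E$ be $T_X$ or $\Omega_X$, let $0\le j\le 2Rm$, and set
$$
\phi_i(k)=h^0(X_i,S^jE(kH))-h^1(X_i,S^jE(kH)).
$$
For $i\ge 3$ the restriction sequence gives $\phi_i(k)-\phi_i(k-1)\ge\phi_{i-1}(k)$, and $\phi_i(k)=0$ for $k\ll 0$. If $ka<-\kappa'(j+n)$, then $(j+n)\xi-kH$ is ample on $\bP(E|_S)$. In this range $\phi_2(k)=0$, by Kodaira vanishing and Serre duality.

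For every $k$ we have $\phi_2=\chi-h^2$. By Serre duality and the proof of Lemma~\ref{ten}(2), the term $h^2$ is at most $r_j(H^n\min(k,0)^2/2+O(|k|+1))$. Also,
$$
\operatorname{ch}_2(S^jE)=-r_j\frac{j(j+n)}{n(n+1)}c_2(X).
$$
Riemann--Roch on $S$ now gives
$$
\phi_2(k)/r_j\ge H^n\max(k,0)^2/2-C\gamma a^{n-2}R^2m^2-O(|k|+1),
$$
with an error term independent of $j$. We sum this inequality $n-2$ times, over the range $-\kappa'(j+n)\le ka\le m$, which contains at most $CRm/a$ integers $k$. Uniformly in $j$, we obtain
$$
h^0(S^jE(mD))\ge\phi_n(m/a)\ge(1-C\gamma R^n-o(1))\,r_j\frac{D^n}{n!}m^n.
$$
By this and Lemma~\ref{ten}(2), there is $c_0=c_0(n)>0$ such that the inequality $\gamma<c_0R^{-n}$ implies the following, for $m\gg 0$ and $j\le 2Rm$:
\begin{itemize}
\item[(a)] $cr_jm^n\le h^0(S^jE(mD))\le Cr_jm^n$.
\item[(b)] The sections of $S^jE(mD)$ generate a subsheaf of rank at least $(1-2^{-n-1})r_j$.
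\end{itemize}
Assume from now on that $\gamma<c_0R^{-n}$. It remains to deduce that $R\le C$.

{\em Step 6}. Set $L_Y=R\xi+D$ on $Y$, and $\beta=(2n-1)/(4n-1)$. By (a), $cR^{n-1}\le\vol(L_Y)\le CR^{n-1}$. We claim that $w=w(L_Y)\le CR^\beta$.

Since $(n-1)/(2n-1)<\beta$, this is clear unless Proposition~\ref{gap} applies to $L_Y$. In that case $-c_1(\cU^\perp)\cdot\alpha\le C$, so the subvariety $F$ is a union of fibres of $\pi$ by Lemma~\ref{hol}(1). Thus a non-zero section $s$ of $S^{Rm}\Omega_X(mD)$ has order at least $wm/2$ at a very general point of $X$. Replacing $s$ by a power, we may assume $m\gg 0$.

By (b), the products $ss'$, for $s'\in H^0(S^{Rm}\Omega_X(mD))$, generate a subsheaf of $S^{2Rm}\Omega_X(2mD)$ of rank at least $r_{Rm}/2\ge 2^{-n}r_{2Rm}$. By (b) again, one of them pairs non-trivially with a section of $S^{2Rm}T_X(mD)$. The result is a non-zero section of $3mD$, of order at least $wm/2$ at a very general point. Hence $w\le 6w(D)\le C$, and the claim holds.

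Let $s\in H^0(Y,j\xi+mD)$ be non-zero, with $j\le Rm$. After passing to a power, we may multiply $s$ by a non-zero section of $(2Rm-j)\xi+mD$, which gives a section of $2mL_Y$. So $s$ has order at most $2wm$ at a very general point. For a tensor product of two such spaces, choose in each factor a basis with linearly independent initial forms. We conclude:
\begin{itemize}
\item[(c)] Let $y_1,y_2\in Y$ be very general, possibly equal, and let $j_1,j_2\le Rm$. Then a non-zero section of $(j_1\xi+mD)\boxtimes(j_2\xi+mD)$ has order at most $CR^\beta m$ at $(y_1,y_2)$.
\end{itemize}

{\em Step 7}. Set $L_Z=R\xi+D\boxtimes D$ on $Z$, and $d=\dim Z=4n-1$. The weight decomposition for the action of $\C^*$ is
$$
H^0(Z,mL_Z)=\bigoplus_{j_1+j_2=Rm}H^0(Y,j_1\xi+mD)\otimes H^0(Y,j_2\xi+mD).
$$
By (a), $cR^{2n-1}\le\vol(L_Z)\le CR^{2n-1}$. The open subset $v_1\ne 0,\ v_2\ne 0$ of $Z$ is a $\C^*$-bundle over $Y\times Y$. On this subset, a weight vector has the same order at a point as the corresponding section on $Y\times Y$ has at its image.

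We claim that $w(L_Z)\le CR^\beta$. Again, this is clear unless Proposition~\ref{gap} applies. In that case $F$ is $\C^*$-invariant, by Lemma~\ref{hol}(2). So the section with multiplicity at least $w(L_Z)m/2$ along $F$ may be taken to be a weight vector, and the claim follows from (c).

By Lemma~\ref{jets}, for $m\gg 0$ the sections of $mL_Z$ generate jets of order $l=\lfloor cR^\beta m\rfloor$ at a general point. Set
$$
N=\binom{l+d}{d}\ge cR^{2n-1}m^d.
$$
Choose weight vectors $s_1,\ldots,s_N$ with generically independent $l$-jets. Their Wronskian $\sigma$ is a non-zero section of
$$
\det J^l(mL_Z)=NmL_Z+\frac{Nl}{d+1}K_Z,
$$
and it is a weight vector. Since $K_Z=-2n\xi$, it corresponds to a section of $(j_1\xi+NmD)\boxtimes(j_2\xi+NmD)$ on $Y\times Y$, with $j_1+j_2\le RNm$.

{\em Step 8}. Embed $Y$ in $Z$ by $(x,[v])\mapsto(x,x,[v,v])$. The conormal bundle is an extension of $\pi^*\Omega_X(-\xi)$ by $\pi^*\Omega_X$. For $p\le Rm$, the sections of $mL_Z$ with multiplicity at least $p$ along $Y$ therefore form a subspace of codimension at most
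$$
\sum_{i+k<p}h^0(X,S^i\Omega_X\otimes S^k\Omega_X\otimes S^{Rm-k}\Omega_X(2mD)).
$$
By Lemma~\ref{ten}(2), this sum is at most $Cp^{2n}(Rm)^{n-1}m^n$. It is at most $N/2$ for $p=\lfloor c_1R^{1/2}m\rfloor$, if $c_1=c_1(n)>0$ is small. After a linear change of $s_1,\ldots,s_N$, at least half of them have multiplicity at least $p$ along $Y$. Hence
$$
\mult_Y\sigma\ge N(p-l)/2.
$$
On the other hand, (c) with $y_1=y_2$ gives $\mult_Y\sigma\le CR^\beta Nm$. We obtain $R^{1/2}\le CR^\beta$. Since $\beta<1/2$, this bounds $R$ in terms of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rat}]
{\em Step 1}. The nef cone is locally rational polyhedral inside the big cone (Kawamata~\cite{Ka}, Theorem 5.7). Its boundary has no non-zero rational point, so it contains no big class. Therefore the nef and pseudoeffective cones coincide, and the polynomial $P(D)=D^n$ vanishes on their boundary.

{\em Step 2}. We claim that $\gamma$ and $\gamma^{-1}$ are bounded on the ample cone. Let $D$ be ample with $D^n=1$. By Theorem~\ref{chern}, we may assume that $M\cdot D^{n-1}\le C$ for some non-trivial pseudoeffective line bundle $M$, where $C$ depends only on $n$. By assumption $M$ is ample, so $M^n\ge 1$. The Khovanskii--Teissier inequalities give $M^k\cdot D^{n-k}\le C^k$. By Siu's criterion (\cite{La}, Theorem 2.2.15), the classes
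$$
2nC\,D-M\quad\mbox{and}\quad 2nC^{n-1}M-D
$$
are big, hence nef. Since $c_2(X)$ is non-negative on products of nef classes, $\gamma(D)$ and $c_2(X)\cdot M^{n-2}$ differ by a bounded factor. The latter number is positive, and it takes finitely many values by Theorem~\ref{fin}. This proves the claim.

{\em Step 3}. Let $A$ be an ample line bundle and let $x\ne 0$ be a boundary point of the nef cone. The polynomial $P(x+tA)$ vanishes at $t=0$ to some order $k$, with $0<k<n$. By Step 2, the polynomial $c_2(X)\cdot(x+tA)^{n-2}$ vanishes to order exactly $k-2k/n$. This number must be an integer, so $k=n/2$.

For dimension reasons, we may choose $x$ to be a smooth point of the reduced hypersurface $P=0$. Near $x$, this hypersurface coincides with the boundary of the nef cone, so its tangent hyperplane does not contain $A$. Hence the $\Q$-irreducible factor $q$ of $P$ which vanishes at $x$ has multiplicity $n/2$. It is not linear, since there are no rational boundary points near $x$. Therefore $q$ is quadratic and $P$ is proportional to $q^{n/2}$.

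Normalize $q$ by $q(A)>0$. By the Hodge index theorem it has signature $(1,\rho(X)-1)$, and by Step 1 the ample cone is a connected component of $\{q>0\}$. So $q$ is anisotropic, and Meyer's theorem gives $\rho(X)\le 4$. Finally, the orbit of $A$ under the integral orthogonal group of $q$ contains infinitely many ample classes, all of the same volume. By Theorem~\ref{fin}, $\Aut(X)$ is infinite.
\end{proof}

\section{Existence of rational curves}

In the next three statements, $X$ is an irreducible manifold of dimension $n$ without rational curves. By the Cone Theorem for $K_X+\epsilon E$, every effective divisor $E$ on $X$ is nef. In particular, big classes are ample. By Theorem~\ref{sa}, every nef line bundle on $X$ is semiample. A {\em fibration} is a contraction $f\colon X\to B$ with $0<\dim B<n$.

\begin{lem}\label{vert}
Let $f\colon X\to B$ be a fibration, and let $E$ be a prime divisor which does not dominate $B$. Then $E$ is the pullback of an effective $\Q$-Cartier divisor. In particular, $f(E)$ is a divisor, and $B$ is $\Q$-factorial.
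\end{lem}

\begin{proof}
Let $A$ be an effective ample Cartier divisor containing $f(E)$. Both $E$ and $f^*A-E$ are nef, so $E$ is numerically trivial on the fibres of $f$. Since $E$ is semiample, the morphism defined by $|mE|$ factors through $f$. Hence $mE$ is the pullback of an effective Cartier divisor with support $f(E)$. Every prime divisor of $B$ is of the form $f(E)$.
\end{proof}

\begin{prop}\label{pi}
The general fibre $F$ of a fibration $f\colon X\to B$ has finite fundamental group.
\end{prop}

\begin{proof}
{\em Step 1}. Assume the contrary. Then $F=(A\times W)/G$, with $A$ an abelian variety of positive dimension and $W$ simply connected. The general fibre $L$ of $F\to W/G$ is an \'etale quotient of $A$. This contraction is canonical: it is tangent to the largest direct summand of $T_F$ which becomes trivial on a finite \'etale cover. So it descends from the geometric generic fibre to the generic fibre of $f$. It then extends to a proper morphism $f^{-1}(B^0)\to B'$ over a dense open subset $B^0\subseteq B$.

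Let $M$ be the closure in $X$ of the pullback of a general very ample divisor on $B'$. It is semiample and disjoint from a general $L$, and its Iitaka dimension is at least $\dim B'$. Hence it defines a fibration with general fibre $L$. We may therefore assume that $F$ itself is an \'etale quotient of an abelian variety.

{\em Step 2}. Shrink $B^0$, and set $X^0=f^{-1}(B^0)$. For $x\in X^0$, the translations in the fundamental group of the fibre through $x$ form a lattice $\Lambda_x$ in the tangent space of that fibre. After a finite \'etale base change of $B^0$, the covers defined by these subgroups form an abelian scheme, and $\Lambda$ is the image of its period lattice. Thus $\Lambda$ is a local system on $X^0$, whose local sections are holomorphic vector fields.

Let $E\subseteq X\setminus X^0$ be a prime divisor. By Lemma~\ref{vert}, $f(E)$ is a divisor and $E=f^{-1}f(E)$. Let $\Gamma\subseteq B$ be a general complete intersection curve, and let $p\in\Gamma\cap f(E)$. Then $X_\Gamma=f^{-1}(\Gamma)$ is smooth, and generically transversal to $E$.

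After a finite base change $(\Gamma',p')\to(\Gamma,p)$, the above cover of the generic fibre is an abelian variety with semistable reduction at $p'$. It has a regular projective model $\cA$ near $p'$ which is an abelian scheme if the reduction is good, and whose special fibre has only uniruled components otherwise (K\"unnemann~\cite{Ku}, Sections 3 and 4). The map $\varphi\colon\cA\dashrightarrow X_\Gamma$ is a morphism, since $X$ has no rational curves. It maps the special fibre onto $f^{-1}(p)$, so it is generically finite on some component. This component is not uniruled. Therefore $\cA$ is an abelian scheme.

{\em Step 3}. At a general point $a$ of the special fibre $\cA_{p'}$, the restriction of $\varphi$ to $\cA_{p'}$ is an immersion. In suitable coordinates at $a$ and $\varphi(a)$, we have $\varphi(s,u)=(s^e,u)$, and the first coordinates define $\cA_{p'}$ and $E\cap X_\Gamma$. Near $\varphi(a)$, the sections of $\Lambda$ are the multivalued fields $d\varphi(\nu)$, where $\nu$ runs through the period vector fields of $\cA$. In particular, they are bounded. Let $T$ be the monodromy of $\Lambda$ around $E$, and let $\zeta=\exp(2\pi i/e)$. Then
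$$
d\varphi_{(\zeta s,u)}(\nu)=d\varphi_{(s,u)}(T\nu).
$$
Letting $s\to 0$, we obtain $T\nu=\nu$.

Thus $\Lambda$ has trivial monodromy around every divisor in $X\setminus X^0$. Since $X$ is simply connected, $\Lambda$ is constant. A non-zero section of $\Lambda$ is a vector field on $X^0$. As $\Gamma$ varies, we see that it is bounded on a family of discs transversal to each $E$ and covering an open subset of $X$. So its Laurent expansion along $E$ has no negative terms, and it extends to $X$. This contradicts $H^0(X,T_X)=0$.
\end{proof}

\begin{prop}\label{rho}
Let $f\colon X\to B$ be a fibration for which $\dim B$ is minimal, and let $F$ be a general fibre. Then $\rho(X)\le\rho(F)+1$.
\end{prop}

\begin{proof}
A line bundle which is numerically trivial on $F$ has a multiple which is trivial on all general fibres, by Proposition~\ref{pi}. This multiple is represented by a vertical divisor, and Lemma~\ref{vert} shows that it comes from $B$. Hence $\rho(X)\le\rho(F)+\rho(B)$.

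Effective divisors on $B$ are nef, since their pullbacks are. So big divisors on $B$ are ample. A numerically non-trivial nef $\Q$-divisor on $B$ is semiample, and it is big by the minimality of $\dim B$. Therefore every non-zero rational nef class on $B$ is ample.

By Ambro's canonical bundle formula (\cite{Am}, Theorem 0.2), there is an effective $\Q$-divisor $\Delta$ such that $(B,\Delta)$ is Kawamata log terminal and $K_B+\Delta\sim_\Q 0$. Suppose $\Delta=0$. By Lemma~\ref{vert}, the preimage of the singular locus of $B$ has codimension at least two. So the saturation of $f^*\Omega_B$ in $\Omega_X$ has non-negative degree, contrary to stability. Thus $\Delta\ne 0$, and $-K_B\equiv\Delta$ is ample. By the Cone Theorem, the nef cone of $B$ is rational polyhedral. Its boundary has no non-zero rational point, so $\rho(B)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume that $X$ has no rational curves. We prove $\rho(X)\le n$ by induction on $n=\dim X$. The Picard number is additive on products of simply connected manifolds, so we may assume that $X$ is irreducible. Projective K3 surfaces contain rational curves~\cite{MM}, hence $n\ge 3$.

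Suppose that $X$ has a fibration, and let $F$ be as in Proposition~\ref{rho}. By Proposition~\ref{pi}, its universal cover $\tilde F$ is projective. It has trivial canonical bundle and no rational curves. By induction,
$$
\rho(X)\le\rho(F)+1\le\rho(\tilde F)+1\le\dim F+1\le n.
$$

Suppose that $X$ has no fibration. Then every non-trivial nef line bundle is big, hence ample. If $X$ is a strict Calabi--Yau manifold, Theorem~\ref{rat} gives either $\rho(X)=1$, or $\rho(X)\le 4\le n$. If $X$ is hyperk\"ahler, then $D^n$ is proportional to $q(D)^{n/2}$ for the Beauville--Bogomolov form $q$, and the ample cone is a component of $\{q>0\}$. So $q$ is anisotropic on $N^1(X)_\Q$, and $\rho(X)\le 4\le n$ by Meyer's theorem.
\end{proof}

\begin{cor}\label{c1}
Let $X$ be a projective manifold of dimension $n$ with $K_X\equiv 0$. If $\rho(X)>n^2$, then $X$ contains a rational curve. This fails for $\rho(X)=n^2$.
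\end{cor}

\begin{proof}
Let $A\times W$ be a finite \'etale cover as in Section 1, and set $a=\dim A$. If $X$ has no rational curves, then
$$
\rho(X)\le\rho(A)+\rho(W)\le a^2+n-a\le n^2.
$$
Equality holds for the $n$-th power of an elliptic curve with complex multiplication.
\end{proof}

\begin{cor}\label{red}
Suppose that some simply connected projective manifold of positive dimension with trivial canonical bundle has no rational curves. Then such a manifold $X$ of least dimension $n$ is irreducible and has no fibration. Moreover, one of the following holds:
\begin{itemize}
\item[(1)] $\rho(X)=1$.
\item[(2)] $n$ is even, $2\le\rho(X)\le 4$, and $D^n$ is proportional to a power of an anisotropic rational quadratic form.
\end{itemize}
\end{cor}

\begin{proof}
A proper factor of $X$, or the universal cover of the general fibre of a fibration, would be an example of smaller dimension. The rest is the last paragraph of the proof of Theorem~\ref{main}.
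\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[Am]{Am} F. Ambro, {\em The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).

\bibitem[AI]{AI} F. Ambro and A. Ito, {\em Successive minima of line bundles}, Adv. Math. 365 (2020), arXiv:1901.09341.

\bibitem[An]{An} F. Anella, {\em Rational curves on fibered varieties}, arXiv:1809.09454.

\bibitem[Be]{Be} A. Beauville, {\em Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983); {\em Some remarks on K\"ahler manifolds with $c_1=0$}, Progr. Math. 39 (1983).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, {\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[CP]{CP} F. Campana and M. P\u aun, {\em Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

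\bibitem[CaP]{CaP} J. Cao and M. P\u aun, {\em Jet estimates and canonical non-vanishing -- A survey}, arXiv:2612.21064.

\bibitem[De]{De} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DF]{DF} S. Diverio and A. Ferretti, {\em On a conjecture of Oguiso about rational curves on Calabi--Yau threefolds}, Comment. Math. Helv. 89 (2014).

\bibitem[DFM]{DFM} S. Diverio, C. Fontanari and D. Martinelli, {\em Rational curves on fibered Calabi--Yau manifolds}, Doc. Math. 24 (2019).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, {\em Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[FL]{FL} M. Fulger and V. Lozovanu, {\em Infinitesimal successive minima, partial jets and convex geometry}, preprint.

\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, {\em Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

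\bibitem[HW]{HW} D. R. Heath-Brown and P. M. H. Wilson, {\em Calabi--Yau threefolds with $\rho>13$}, Math. Ann. 294 (1992).

\bibitem[HK]{HK} J.-M. Hwang and J. Keum, {\em Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[Kan]{Kan} A. Kanazawa, {\em Chern bounds and tangent geometry of polarized Calabi--Yau threefolds}, arXiv:2609.17513.

\bibitem[Ka]{Ka} Y. Kawamata, {\em Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. 127 (1988).

\bibitem[K\"u]{Ku} K. K\"unnemann, {\em Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. 95 (1998).

\bibitem[La]{La} R. Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Mi]{Mi} Y. Miyaoka, {\em The Chern classes and Kodaira dimension of a minimal variety}, Adv. Stud. Pure Math. 10 (1987).

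\bibitem[MM]{MM} S. Mori and S. Mukai, {\em The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. 1016 (1983).

\bibitem[Na]{Na} M. Nakamaye, {\em Seshadri constants and the geometry of surfaces}, J. Reine Angew. Math. 564 (2003); {\em Seshadri constants at very general points}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[Og]{Og} K. Oguiso, {\em On algebraic fiber space structures on a Calabi--Yau 3-fold}, Internat. J. Math. 4 (1993).

\bibitem[O1]{O1} OpenAI, {\em Log abundance in characteristic zero}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, {\em Numerical semiampleness of nef adjoint classes on compact K\"ahler manifolds}, preprint, October 2026, github.com/openai/math.

\bibitem[Pe]{Pe} T. Peternell, {\em Calabi--Yau manifolds and a conjecture of Kobayashi}, Math. Z. 207 (1991).

\bibitem[RR]{RR} S. Ramanan and A. Ramanathan, {\em Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984).

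\bibitem[Se]{Se} D. Serebrennikov, {\em Constructibility aspects of the cone conjecture}, arXiv:2604.27303.

\bibitem[Wi]{Wi} P. M. H. Wilson, {\em Calabi--Yau manifolds with large Picard number}, Invent. Math. 98 (1989).

\end{thebibliography}

\end{document}
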